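\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Jap}[1]{\langle #1\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{abstract}
We prove that the isotropic Landau equation $\partial_t f=(-\Delta)^{-1}f\cdot\Delta f+f^2$ on $\R^3$ has exactly one global weak solution starting from any finite non-negative measure. The solution is smooth for positive time, satisfies $f\le C/t$ with an absolute constant, and converges after rescaling to a self-similar profile. Uniqueness follows from a contraction principle: the $L^2$ distance between the Newtonian potentials of two solutions never increases. We obtain corresponding results for all potentials $\gamma\in[-3,-2)$.
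\end{abstract}

\title{Global Well-Posedness for an Isotropic Landau Model with Measure Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We study the Cauchy problem for the isotropic Landau, or \textit{Krieger-Strain}, equation
\begin{equation}\label{eq:KS}
\partial_t f=\partial_{v_i}\int_{\R^3}|v-w|^{2+\gamma}(\partial_{v_i}-\partial_{w_i})[f(v)f(w)]\dd w,
\end{equation}
where $f\ge0$ and $\gamma\in[-3,-2)$. The omitted endpoint $\gamma=-2$ is the heat equation. Carrying out the derivatives gives
\begin{equation}\label{eq:nondiv}
\partial_t f=\dv\big(a[f]\nabla f-f\nabla a[f]\big)=a[f]\Delta f-(2+\gamma)h[f]f .
\end{equation}
Here $a[f]=f*|\cdot|^{2+\gamma}$, while $h[f]=(3+\gamma)f*|\cdot|^\gamma$ if $\gamma>-3$ and $h[f]=4\pi f$ if $\gamma=-3$. Up to a factor $4\pi$ in time, the \textit{Coulomb} case $\gamma=-3$ reads
\begin{equation}\label{eq:Coulomb}
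\partial_t f=(-\Delta)^{-1}f\cdot\Delta f+f^2 .
\end{equation}

Bowman and Ji \cite{BJ} proved that \eqref{eq:KS} has a global smooth solution when the initial data is bounded, has sufficiently many moments, and has finite Fisher information. We remove all three assumptions. We also prove uniqueness among all weak solutions, and we find the optimal smoothing rate and the long-time behavior.

To define weak solutions, let $K(z)=|z|^{2+\gamma}$ and
\[
\cL\varphi(v,w)=K(v-w)\big(\Delta\varphi(v)+\Delta\varphi(w)\big)+2\nabla K(v-w)\cdot\big(\nabla\varphi(v)-\nabla\varphi(w)\big).
\]
A \textit{weak solution} on $[0,T]$ with initial data $\mu$ is a narrowly continuous curve $t\mapsto f_t$ of finite non-negative measures on $\R^3$ such that
\begin{equation}\label{eq:energy}
\int_0^T\iint K(v-w)\dd f_t(v)\dd f_t(w)\dd t<\infty
\end{equation}
and, for all $t\in[0,T]$ and $\varphi\in C_c^\infty(\R^3)$,
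\begin{equation}\label{eq:weak}
\int\varphi\dd f_t=\int\varphi\dd\mu+\frac12\int_0^t\iint\cL\varphi(v,w)\dd f_s(v)\dd f_s(w)\dd s .
\end{equation}
Condition \eqref{eq:energy} is the usual one that makes \eqref{eq:weak} converge absolutely. No entropy or energy inequality is imposed. A global weak solution is a weak solution on every $[0,T]$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\gamma\in[-3,-2)$ and let $\mu$ be a non-negative measure on $\R^3$ of mass $0<M<\infty$. Then \eqref{eq:KS} has a global weak solution $f$ with initial data $\mu$, and every weak solution on an interval $[0,T]$ with this data coincides with $f$. On $(0,\infty)\times\R^3$ the solution is $C^\infty$, strictly positive and classical, and
\begin{equation}\label{eq:mainbounds}
h[f](t,v)\le\frac Ct,\qquad a[f](t,v)\le CM(Mt)^{-(2+\gamma)/\gamma},
\end{equation}
where $C$ depends only on $\gamma$. In particular, in the Coulomb case, $\|f(t)\|_{L^\infty}\le C/t$ with an absolute constant.
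\end{thm}

The first bound in \eqref{eq:mainbounds} does not involve the initial data at all. It should be compared with the semilinear heat equation $\partial_tu=\Delta u+u^2$, whose solutions can blow up.

Uniqueness comes from a second monotonicity property of the flow, alongside that of the Fisher information. For finite measures $f$ and $g$, define the \textit{energy distance} $d_\gamma(f,g)\in[0,\infty]$ by
\[
d_\gamma(f,g)^2=\int_{\R^3}|\hat f(\zeta)-\hat g(\zeta)|^2\,|\zeta|^{-7-\gamma}\dd\zeta .
\]
When $\gamma=-3$, this distance is a constant multiple of $\|a[f]-a[g]\|_{L^2}$.

\begin{thm}\label{thm:contraction}
Let $\gamma\in[-3,-2)$ and let $f,g$ be weak solutions of \eqref{eq:KS} on $[0,T]$. Then $t\mapsto d_\gamma(f_t,g_t)$ is non-increasing.
\end{thm}

Since Dirac masses are allowed as data, continuous dependence determines the behavior as $t\to\infty$.

\begin{thm}\label{thm:asymptotics}
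Let $f$ be the solution of Theorem \ref{thm:main}.
\begin{enumerate}
\item If $\mu_n\to\mu$ narrowly, then the corresponding solutions converge to $f$ in $C^\infty_{\rm loc}((0,\infty)\times\R^3)$, and in $L^1(\R^3)$ at each positive time.
\item There is a smooth, positive, radial probability density $\Psi$, depending only on $\gamma$, such that
\begin{equation}\label{eq:profile}
M^{-1}(Mt)^{3/|\gamma|}f\big(t,(Mt)^{1/|\gamma|}v\big)\longrightarrow\Psi(v)\qquad\text{as }t\to\infty
\end{equation}
in $L^1(\R^3)$ and in $C^\infty_{\rm loc}(\R^3)$. If $\mu=M\delta_0$, the two sides are equal for all $t>0$.
\end{enumerate}
\end{thm}

The solution starting from $M\delta_0$ shows that both bounds in \eqref{eq:mainbounds} are optimal up to the constant. We do not treat infinite mass, other dimensions, or well-posedness for $\gamma<-3$, and we claim nothing about the Landau equation itself.

\subsection{History and Related Work}
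Krieger and Strain \cite{KS} proposed \eqref{eq:Coulomb} as a model for the Landau-Coulomb equation. They proved global existence for radially decreasing data with a weakened reaction term; see also \cite{GKS}. Gualdani and Guillen \cite{GG16} treated the full equation for radially decreasing data, and Gualdani and Zamponi \cite{GZ} constructed weak solutions for even data. Symmetry was dropped for $\gamma$ near $-2$ in \cite{GG22}. Bowman and Ji \cite{BJ} then reached all $\gamma\in[-3,-2]$ by adapting the Fisher information method of Guillen and Silvestre \cite{GS}. Their uniqueness statement concerns solutions in a weighted $H^3$ space.

More is known for the Landau-Coulomb equation. Ji \cite{JiDiss} and Desvillettes, Golding, Gualdani and Loher \cite{DGGL} obtained smooth solutions from data with finite entropy and some moments. Xu \cite{Xu} recently proved an a priori $L^\infty$ bound at positive times in terms of mass, energy and entropy. Uniqueness is known under conditions at or above the level of $L^{3/2}$; see \cite{Fournier,HJL} and the account in \cite{GGN}.

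Gismondi, Golding and Novack \cite{GGN} note that no rough-data theory had been established for \eqref{eq:Coulomb}. They ask whether the instabilities of the semilinear heat equation below $L^{3/2}$, such as the non-uniqueness found by Haraux and Weissler \cite{HW}, persist for this equation. Theorems \ref{thm:main} and \ref{thm:asymptotics} show that they do not, for weak solutions of finite mass. In the Coulomb case, \eqref{eq:energy} holds whenever $f\in L^2_tL^{6/5}_v$, and the exponent $6/5$ cannot be lowered. Indeed, for each $p<6/5$, \cite{GGN} constructs non-trivial non-negative stationary solutions in $L^1\cap L^p$, in a generalized sense defined by mollification. By \eqref{eq:mainbounds}, these differ from our solutions with the same data.

\subsection{Outline of Paper and Main Ideas}
The collision operator is a symmetric bilinear form $Q$, so the difference of two solutions satisfies $\partial_t(f-g)=Q(f+g,f-g)$. The right-hand side is a superposition, with non-negative weights, of translates of the single linear operator $Q(\delta_0,\cdot)$. Thus any translation-invariant Hilbert norm in which this operator is dissipative is contracted by the nonlinear flow. In Section \ref{sec:form} we show that the energy distance has this property. We diagonalize the quadratic form with spherical harmonics and the Mellin transform, as is standard for sharp Hardy inequalities \cite{Yafaev}. Fourier distances are known to be non-expanding for Maxwell molecules \cite{TV}, and a negative Sobolev norm was used for uniqueness for the Landau equation in \cite{HJL}. We have not found the present contraction in the literature.

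For weak solutions the computation requires $a[f]^2f$ to be integrable, which is more than \eqref{eq:energy} provides. In Section \ref{sec:contraction} we show that this holds automatically, by a two-particle virial identity. The growth of the second moment was used for stationary solutions in \cite{GGN}, and a two-particle moment plays a similar role for the Keller-Segel equation in \cite{FT}.

Sections \ref{sec:fisher} and \ref{sec:smoothing} contain the smoothing estimates. We rely on the doubling of variables of \cite{GS,BJ} and on Ji's inequality on the sphere \cite{JiSphere}. The dissipation of the Fisher information was first used for smoothing in \cite{JiDiss}. The closest predecessor of Section \ref{sec:fisher} is \cite{Xu}, which derives a Riccati inequality for a negatively weighted Fisher information of the Landau equation. The new point here is to couple such a functional with a weighted mass instead of a conserved quantity. The resulting estimate can be applied at every point and every scale. Section \ref{sec:conclusion} completes the proofs, and Appendix \ref{sec:appendix} collects three technical lemmas.

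\section{Preliminary Set-up}\label{sec:prelim}

From now on we write
\[
\lambda=-2-\gamma\in(0,1],\qquad K(z)=|z|^{-\lambda},\qquad \Jap v=(1+|v|^2)^{1/2}.
\]
Then $-\Delta a[f]=\lambda h[f]$. Constants $c,C>0$ depend only on $\gamma$ unless indicated otherwise. If $f$ is a solution, then for $T,\ell>0$ and $x\in\R^3$ so is
\begin{equation}\label{eq:scaling}
\tilde f(t,v)=T\ell^{1-\lambda}f(Tt,x+\ell v),\qquad\text{and}\qquad a[\tilde f]=T\ell^{-2}a[f],\quad h[\tilde f]=Th[f]
\end{equation}
at corresponding points.

The function $\cL\varphi$ is symmetric in $(v,w)$ and satisfies
\begin{equation}\label{eq:Lbound}
|\cL\varphi(v,w)|\le C\|D^2\varphi\|_{L^\infty}K(v-w).
\end{equation}
By a cutoff and dominated convergence, \eqref{eq:weak} therefore extends to smooth $\varphi$ that are bounded together with their first two derivatives. In particular, weak solutions conserve mass.

We approximate the energy distance with Gaussians. For $0<\eps<R<\infty$, let
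\[
W_{\eps,R}(x)=\frac1{2\Gamma(\lambda/2)}\int_\eps^Re^{-|x|^2/\tau}\tau^{-\lambda/2}\dd\tau,\qquad
K_{\eps,R}(x)=\frac1{\Gamma(\lambda/2)}\int_\eps^Re^{-|x|^2/\tau}\tau^{-1-\lambda/2}\dd\tau .
\]
Then $\nabla W_{\eps,R}=-xK_{\eps,R}$. As $\eps\downarrow0$ and $R\uparrow\infty$, we have $K_{\eps,R}\uparrow K$ and $\widehat W_{\eps,R}\uparrow c|\zeta|^{\lambda-5}$. Hence
\begin{equation}\label{eq:approx}
\iint W_{\eps,R}(v-x)\dd\eta(v)\dd\eta(x)\uparrow c\,d_\gamma(f,g)^2,\qquad\eta=f-g .
\end{equation}
Define the three-point kernel
\[
\cK_{\eps,R}(v,w,x)=\cL\big[W_{\eps,R}(\cdot-x)\big](v,w).
\]
It involves only the vector field $-xK_{\eps,R}$, so it is also defined when $\eps=0$ or $R=\infty$. We write $\cK=\cK_{0,\infty}$. This is the kernel associated with
\[
W(x)=-\frac{|x|^{2-\lambda}}{2-\lambda},\qquad D^2W(x)=-K(x)\big(\mathrm{Id}-\lambda\,\hat x\otimes\hat x\big),\qquad \hat x=\frac{x}{|x|}.
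\]

\begin{lem}\label{lem:quadratic}
Let $f,g$ be weak solutions, where $g=0$ is allowed, and let $\eta=f-g$. For $0<\eps<R<\infty$, the left-hand side of \eqref{eq:approx} is absolutely continuous in time, with derivative
\[
\iiint\cK_{\eps,R}(v,w,x)\dd\eta(x)\dd(f\otimes f-g\otimes g)(v,w).
\]
\end{lem}

\begin{proof}
The quantity equals $(2\pi)^{-3}\int\widehat W_{\eps,R}|\hat\eta|^2\dd\zeta$. By \eqref{eq:weak} with $\varphi=e^{-i\zeta\cdot v}$, the function $\hat\eta(\cdot,\zeta)$ is absolutely continuous. By \eqref{eq:energy} and \eqref{eq:Lbound}, its derivative is at most $|\zeta|^2$ times a fixed integrable function of time. Since $W_{\eps,R}$ is a Schwartz function, the product rule and Fubini's theorem give the claim.
\end{proof}

The a priori estimates will be proved in the following class. A solution is \textit{regular} if it is smooth on $[0,\infty)\times\R^3$ and, for some $N\ge20$, it satisfies
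\[
f\ge c\Jap v^{-N},\qquad|\partial_t^k\nabla^jf|\le C_{jk}\Jap v^{2-N}\quad\text{for all }j,k\ge0
\]
on each bounded time interval, with constants depending on $f$ and the interval. This class is invariant under \eqref{eq:scaling}. In it, $|\nabla^j\log f|\le C_j\Jap v^{2j}$ for $j\geq 1$, which justifies the integrations by parts in Section \ref{sec:fisher}.

\begin{prop}[Essentially from \cite{BJ}]\label{prop:regular}
Fix $N$ sufficiently large. For every $0\le g\in C_c^\infty(\R^3)$ and $\delta>0$, there is a regular solution with initial data $f_{\rm in}=g+\delta\Jap v^{-N}$.
\end{prop}

\begin{proof}
The data is bounded, has finite Fisher information, and has all moments of order less than $N-3$. Also $\|\Jap v^{N-2}\nabla^jf_{\rm in}\|_{L^2}<\infty$ for all $j$. By \cite[Theorem 1.2, Proposition 7.1, Corollary 7.2]{BJ}, there is a global non-negative solution for which these weighted norms stay bounded on bounded time intervals. The Sobolev embedding and the equation give the upper bounds. Finally, $\partial_tf\ge a[f]\Delta f$ with $a[f]$ bounded, and $\Delta\Jap v^{-N}\ge-3N\Jap v^{-N}$. The comparison principle gives $f\ge\delta e^{-Ct}\Jap v^{-N}$.
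\end{proof}

\section{The Linearization at a Point Mass}\label{sec:form}

For signed measures $\eta,\eta'$, set
\[
q(\eta,\eta')=\iint\cK(v,0,x)\dd\eta(v)\dd\eta'(x).
\]
This section proves the following proposition, on which Theorem \ref{thm:contraction} rests. By Lemma \ref{lem:kernels}, its hypothesis makes the integral converge absolutely.

\begin{prop}\label{prop:form}
Let $\eta$ be a finite signed measure with $\iint K(v)\big(K(v-x)+K(x)\big)\dd|\eta|(v)\dd|\eta|(x)<\infty$. Then $q(\eta,\eta)\le0$.
\end{prop}

We first check the sign of the multiplier that will appear. For an integer $n\ge0$ and $\tau>0$, let
\[
X=n(n+1)+\tau^2,\qquad P=(2+i\tau)(3+i\tau)-n(n+1)=6-X+5i\tau,\qquad Z=|P|^2-2(2+i\tau)\overline P .
\]
The next lemma is what the Coulomb case requires.

\begin{lem}\label{lem:Coulomb}
We have $\re[(X+i\tau)Z]\ge0$ and $\re Z\ge0$.
\end{lem}

\begin{proof}
Expanding gives $Z=(X-2)(X-6)+15\tau^2+2i\tau(X+4)$, so
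\[
\re[(X+i\tau)Z]=X(X-2)(X-6)+(13X-8)\tau^2 .
\]
This equals $\tau^2(\tau^2+1)(\tau^2+4)$ when $n=0$, and $\tau^2(\tau^2+1)(\tau^2+10)$ when $n=1$. It is positive when $n\ge2$, because then $X>6$. The second claim follows from $X\re Z=\re[(X+i\tau)Z]+\tau\im Z$.
\end{proof}

For general $\lambda$ we need the multiplier of the Riesz potential (see Lemma \ref{lem:Riesz}),
\begin{equation}\label{eq:G}
G_n(\nu)=\frac{\Gamma\big(\frac{n+3-\lambda-\nu}2\big)\,\Gamma\big(\frac{n+3+\nu}2\big)}{\Gamma\big(\frac{n-\nu}2\big)\,\Gamma\big(\frac{n+\lambda+\nu}2\big)} .
\end{equation}

\begin{lem}\label{lem:symbol}
For $0<\lambda\le1$, $n\ge0$ and $\tau>0$,
\[
\re\Big[\overline{G_n(i\tau)}\;\overline P\,\big(P-2\lambda(2+i\tau)\big)\Big]\ge0 .
\]
\end{lem}

\begin{proof}
For $x\geq0$ let $\vartheta(x)=\im\log\Gamma\big(\frac{x+i\tau}2\big)$. The series for the digamma function gives
\[
\vartheta'(x)=\sum_{j\ge0}\frac{\tau}{(x+2j)^2+\tau^2},
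\]
which is decreasing in $x$. An argument of $G_n(i\tau)$ is
\[
\vartheta(n+3)+\vartheta(n)-\vartheta(n+3-\lambda)-\vartheta(n+\lambda).
\]
This vanishes at $\lambda=0$, and its $\lambda$-derivative is $\vartheta'(n+3-\lambda)-\vartheta'(n+\lambda)\le0$. At $\lambda=1$ it equals
\[
\arg(n+1+i\tau)-\arg(n+i\tau)=\arg(X-i\tau)\in(-\pi/2,0).
\]
Therefore $\overline{G_n(i\tau)}$ is a non-negative combination of $1$ and $X+i\tau$. On the other hand,
\[
\overline P\big(P-2\lambda(2+i\tau)\big)=(1-\lambda)|P|^2+\lambda Z .
\]
By Lemma \ref{lem:Coulomb}, all four products in the expansion have non-negative real part.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:form}]
In the first two steps $\eta\in C_c^\infty(\R^3\setminus\{0\})$, and we set
\[
\Theta=\int K(v)\,\hat v\otimes\hat v\;\eta(v)\dd v .
\]

\textbf{Step One: The case $\Theta=0$.}
Let $\Phi=W*\eta$ and $b=K*\eta$. Then $\Delta\Phi=-(3-\lambda)b$. Since $\Theta=0$, we have $b(0)=0$ and $D^2\Phi(0)=0$. Use the coordinates $v=e^s\omega$ with $\omega\in S^2$, and define $u$ and $H$ by
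\[
\Phi(v)-\Phi(0)-v\cdot\nabla\Phi(0)=|v|^2u(s,\omega),\qquad H(s,\omega)=|v|^{3-\lambda}\eta(v).
\]
The functions $u$ and $b$, and all their derivatives in $(s,\omega)$, are $O(e^s)$ as $s\to-\infty$ and $O(e^{-\lambda s})$ as $s\to+\infty$. Moreover,
\[
\Delta\Phi=\big[(\partial_s+2)(\partial_s+3)+\Delta_\omega\big]u,\qquad
\cL\Phi(v,0)=K(v)\big(\Delta\Phi-2\lambda(\partial_s+2)u\big).
\]
Hence
\begin{equation}\label{eq:qcyl}
q(\eta,\eta)=\int\cL\Phi(v,0)\,\eta(v)\dd v=\int_\R\int_{S^2}H\,\big(\Delta\Phi-2\lambda(\partial_s+2)u\big)\dd\omega\dd s .
\end{equation}

Let $Y$ run through a real orthonormal basis of spherical harmonics, and let $n$ be the degree of $Y$. Write $\tilde u(\nu)=\iint u\,e^{-\nu s}Y\dd\omega\dd s$, and similarly for $b$ and $H$. These transforms are holomorphic for $-\lambda<\re\nu<1$. When $-\lambda<\re\nu<0$, Fubini's theorem and Lemma \ref{lem:Riesz} give
\[
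\tilde b(\nu)=\int\eta\;K*\big(|\cdot|^{-3-\nu}Y\big)\dd v=\frac{c}{G_n(\nu)}\tilde H(\nu).
\]
By continuity this also holds at $\nu=i\tau$ with $\tau>0$. Since $-(3-\lambda)\tilde b(i\tau)=P\tilde u(i\tau)$, we obtain $\tilde H(i\tau)=-c\,G_n(i\tau)P\,\tilde u(i\tau)$ with $c>0$. Applying Plancherel's theorem to \eqref{eq:qcyl},
\[
q(\eta,\eta)=-c\sum_Y\int_0^\infty\re\Big[\overline{G_n(i\tau)}\;\overline P\,\big(P-2\lambda(2+i\tau)\big)\Big]\,|\tilde u(i\tau)|^2\dd\tau .
\]
This is non-positive by Lemma \ref{lem:symbol}.

\textbf{Step Two: General $\Theta$.}
Let $\eta_R=R^{\lambda-3}\eta(\cdot/R)$. It has the same matrix $\Theta$ as $\eta$. Also $q(\eta_R,\eta_R)=q(\eta,\eta)$, because $\cK$ is homogeneous of degree $-2\lambda$. Step One applies to $\eta-\eta_R$ and gives
\[
2q(\eta,\eta)\le q(\eta,\eta_R)+q(\eta_R,\eta).
\]
Recall that
\[
\cK(v,0,x)=K(v)\big(\Delta W(v-x)+\Delta W(-x)\big)+2\nabla K(v)\cdot\big(\nabla W(v-x)-\nabla W(-x)\big).
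\]
As $R\to\infty$, this gives
\begin{align*}
\cK(v,0,x)&=-K(v)K(x)\big(6-4\lambda+2\lambda^2(\hat v\cdot\hat x)^2\big)+O(R^{-1-\lambda})&&\text{if }|v|\sim1,\ |x|\sim R,\\
\cK(v,0,x)&=-(3-\lambda)K(v)K(x)+O(R^{-2\lambda})&&\text{if }|v|\sim R,\ |x|\sim1 .
\end{align*}
Since $\|\eta_R\|_{L^1}=O(R^\lambda)$, the errors vanish in the limit, and
\[
2q(\eta,\eta)\le-(9-5\lambda)(\tr\Theta)^2-2\lambda^2|\Theta|^2\le0 .
\]

\textbf{Step Three: Measures.}
The hypothesis implies that $|\eta|$ has no atoms. By dominated convergence, we may assume that $\eta$ is supported in a compact annulus away from the origin. Near this annulus, $\cK(v,0,x)$ is continuous off the diagonal and bounded by $CK(v-x)$, with $C$ depending on the annulus. If $\rho_\delta$ is a standard mollifier, then $K*\rho_\delta*\rho_\delta\le CK$. Dominated convergence therefore gives $q(\eta*\rho_\delta,\eta*\rho_\delta)\to q(\eta,\eta)$, and Step Two applies to $\eta*\rho_\delta$.
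\end{proof}

\begin{remark}
For $n=1$ and $\tau=0$ we have $P-2\lambda(2+i\tau)=4(1-\lambda)$, while $P$ and $G_1(0)$ are positive. Thus Lemma \ref{lem:symbol} fails as soon as $\lambda$ exceeds $1$. The Coulomb case is exactly the endpoint of this argument.
\end{remark}

\section{Contraction and Uniqueness}\label{sec:contraction}

We first show that weak solutions are more integrable than their definition requires.

\begin{lem}\label{lem:gain}
Every weak solution on $[0,T]$ satisfies $\int_0^T\int a[f]^2\dd f\dd t<\infty$.
\end{lem}

\begin{proof}
Let $M$ be the mass. Apply Lemma \ref{lem:quadratic} with $g=0$ and $R=1$. Since $0\le W_{\eps,1}\le C$ uniformly in $\eps$,
\[
-\int_0^T\iiint\cK_{\eps,1}\dd f\dd f\dd f\dd t\le CM^2 .
\]
Now $\cK_{\eps,1}=\cK_{\eps,\infty}-\cK_{1,\infty}$. Parts (2) and (3) of Lemma \ref{lem:kernels} give
\[
2\int_0^T\int a[f]\,(K_{\eps,\infty}*f)\dd f\dd t\le CM^2+CM\int_0^T\int a[f]\dd f\dd t .
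\]
The right-hand side is finite by \eqref{eq:energy}. Let $\eps\downarrow0$ and use monotone convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:contraction}]
Let $\eta=f-g$ and $\sigma=f+g$. By Lemmas \ref{lem:gain} and \ref{lem:trilinear},
\begin{equation}\label{eq:dominating}
\int_0^T\iiint K(v-w)\big(K(v-x)+K(w-x)\big)\dd\sigma\dd\sigma\dd\sigma\dd t=2\int_0^T\int a[\sigma]^2\dd\sigma\dd t<\infty .
\end{equation}
By Lemma \ref{lem:kernels}, this integrand dominates $|\cK_{\eps,R}|$ up to a constant independent of $\eps$ and $R$. Since $\cK_{\eps,R}$ is symmetric in $(v,w)$, we may replace $f\otimes f-g\otimes g$ by $\eta\otimes\sigma$ in Lemma \ref{lem:quadratic}.

Let $t_1<t_2$. If $d_\gamma(f_{t_1},g_{t_1})=\infty$, there is nothing to prove. Otherwise integrate over $[t_1,t_2]$ and send $\eps\downarrow0$ and $R\uparrow\infty$. By \eqref{eq:approx} and dominated convergence,
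\[
c\,d_\gamma(f_{t_2},g_{t_2})^2=c\,d_\gamma(f_{t_1},g_{t_1})^2+\int_{t_1}^{t_2}\int\bigg(\iint\cK(v,w,x)\dd\eta(v)\dd\eta(x)\bigg)\dd\sigma(w)\dd t .
\]
The inner double integral is $q(\eta^w,\eta^w)$, where $\eta^w$ is the translate of $\eta$ by $-w$. By \eqref{eq:dominating} and $|\eta|\le\sigma$, this translate satisfies the hypothesis of Proposition \ref{prop:form} for almost every $t$ and $\sigma$-almost every $w$. Hence the last term is non-positive.
\end{proof}

In particular, two weak solutions with the same initial data are equal.

\section{A Weighted Fisher Information along the Krieger-Strain Flow}\label{sec:fisher}

Let $f$ be a regular solution. Set $\psi=\Jap v^{-\lambda}$ and $\phi=\psi^2$, and define
\[
m(t)=\int\psi f\dd v,\qquad I(t)=\int\phi\,\frac{|\nabla f|^2}f\dd v .
\]
These two quantities satisfy a closed system of inequalities.

\begin{prop}\label{prop:ODE}
For every regular solution, with constants depending only on $\gamma$,
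\begin{equation}\label{eq:ODE}
I'\le-cI^2+Cm^2,\qquad|m'|\le Cm^{2-\lambda/2}(I+m)^{\lambda/2}.
\end{equation}
\end{prop}

We write $a=a[f]$ and use two elementary facts. First, $|v-w|\le\Jap v\Jap w$, so
\begin{equation}\label{eq:alower}
a\ge m\psi .
\end{equation}
Second, $\Jap w\le\Jap v(1+|v-w|)$, so for each $\rho>0$,
\begin{equation}\label{eq:far}
K(v-w)\psi(v)\le C_\rho\,\psi(w)\qquad\text{when }|v-w|\ge\rho .
\end{equation}
We also use Ji's inequality \cite[Theorem 1.1]{JiSphere}: every smooth even function $U$ on $S^2$ satisfies
\begin{equation}\label{eq:Ji}
\int_{S^2}e^U|\nabla_\omega^2U|^2\dd\omega\ge\frac92\int_{S^2}e^U|\nabla_\omega U|^2\dd\omega .
\end{equation}
The next lemma is a localized, coercive version of the Fisher information computation in \cite{BJ}.

\begin{lem}\label{lem:coercive}
Let $U\in C^\infty(\R^3)$ be even and let $\chi\in C_c^\infty(\R^3)$ be non-negative and radial. Then
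\begin{multline*}
\int\chi e^U\big(K|D^2U|^2+D^2U(\nabla K,\nabla U)\big)\dd z\\
\ge\frac14\int\chi e^UK\Big(|D^2U|^2+\frac{|\nabla U|^2}{|z|^2}\Big)\dd z-\int|\nabla\chi|e^UK\frac{|\nabla U|^2}{|z|}\dd z .
\end{multline*}
\end{lem}

\begin{proof}
Denote the left-hand side by $S$. Write $z=e^s\omega$, $p=\partial_sU$, $\theta=\nabla_\omega U$ and $F=e^UK/|z|$. In the polar frame, $|z|\nabla U=(p,\theta)$. The radial, mixed and tangential blocks of $|z|^2D^2U$ are $p_s-p$, $\theta_s-\theta$ and $\nabla^2_\omega U+p\,\mathrm{Id}$. Therefore
\begin{multline*}
S=\iint\chi F\Big[(p_s-p)^2+2|\theta_s-\theta|^2+|\nabla_\omega^2U|^2+2p\Delta_\omega U+2p^2\\
-\lambda(p_s-p)p-\lambda(\theta_s-\theta)\cdot\theta\Big]\dd\omega\dd s .
\end{multline*}
We have $\nabla_\omega F=\theta F$ and $\partial_sF=(p-1-\lambda)F$. Integrating by parts first in $\omega$ and then in $s$,
\[
\iint\chi Fp\,\Delta_\omega U=-\iint\chi F\big(\theta_s\cdot\theta+p|\theta|^2\big)=\iint\chi F\big(\theta_s\cdot\theta-(1+\lambda)|\theta|^2\big)+\iint\chi_sF|\theta|^2 .
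\]
There is no boundary term at $s=-\infty$, since $\theta=O(|z|^2)$ for even $U$. Substituting,
\begin{multline*}
S=\iint\chi F\Big[p_s^2-(2+\lambda)p_sp+(3+\lambda)p^2\Big]\\
+\iint\chi F\Big[2|\theta_s|^2-(2+\lambda)\theta_s\cdot\theta-\lambda|\theta|^2+|\nabla^2_\omega U|^2\Big]+2\iint\chi_sF|\theta|^2 .
\end{multline*}
Minimize over $p_s$ and $\theta_s$, and apply \eqref{eq:Ji} on each sphere. This gives
\begin{equation}\label{eq:Slower}
S\ge\iint\chi F\Big[\Big(2-\frac{\lambda^2}4\Big)p^2+\Big(\frac92-\lambda-\frac{(2+\lambda)^2}8\Big)|\theta|^2\Big]-2\iint|\chi_s|F|\theta|^2 .
\end{equation}
Both coefficients are at least $7/4$ for $0<\lambda\le1$, and $F(p^2+|\theta|^2)\dd\omega\dd s=e^UK|\nabla U|^2|z|^{-2}\dd z$. On the other hand, Young's inequality gives
\[
S\ge\frac12\int\chi e^UK\Big(|D^2U|^2-\frac{|\nabla U|^2}{|z|^2}\Big)\dd z .
\]
The average of these two lower bounds proves the lemma.
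\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ODE}]
Let $u=\log f$ and $A=D^2u$. A star denotes evaluation at $w$ instead of $v$. Set $z=v-w$ and $\xi=\nabla u-\nabla u_*$. Let $\chi=\chi(z)$ be a smooth radial cutoff with values in $[0,1]$, equal to $1$ on $B_{\eps/2}$ and supported in $B_\eps$, where $\eps\le1$ will be fixed in Step Two. Since $|\nabla\phi|\le\phi$, the values $\phi$ and $\phi_*$ are comparable on the support of $\chi$. Define
\begin{gather*}
\cE=\int\phi af,\qquad\cA=\int\phi af|A|^2,\qquad\cB=\int\phi af|\nabla u|^4,\qquad
\cH=\iint\phi ff_*\chi K\frac{|\xi|^2}{|z|^2}.
\end{gather*}
Call a term \textit{negligible} if, for every $\delta>0$, its absolute value is at most $\delta(\cA+\cB+\cH)+C_{\eps,\delta}\cE$. By Young's inequality, $\int\phi af(1+|\nabla u|)^3$ and $\int\phi af|A|(1+|\nabla u|)$ are negligible.

\textbf{Step One: The derivative of $I$.}
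The equation reads $\partial_tf=\dv(fJ)$, where $J=\int Kf_*\xi\dd w$. Thus $\partial_tu=\dv J+J\cdot\nabla u$, and integration by parts gives
\begin{equation}\label{eq:Iprime}
-\frac12I'=\int f\Big(\phi A_{ik}\,\partial_kJ_i+\partial_i\phi\,\partial_ku\,\partial_kJ_i+\frac12|\nabla u|^2J\cdot\nabla\phi\Big)\dd v .
\end{equation}
Here $\partial_kJ_i=aA_{ik}+\int\partial_kK\,\xi_if_*\dd w$. In this integral and in $J$, insert $1=\chi+(1-\chi)$. In the parts containing $1-\chi$, integrate $f_*\nabla u_*=\nabla f_*$ by parts. The kernels $(1-\chi)K$ and $(1-\chi)\nabla K$ and their gradients are bounded by $C_\eps K$. Hence
\[
\partial_kJ_i=aA_{ik}+N_{ik}+O\big(C_\eps a(1+|\nabla u|)\big),\qquad N_{ik}=\int\chi\,\partial_kK\,\xi_if_*\dd w,
\]
and
\[
|J|\le\int\chi K\big(|\nabla u|+|\nabla u_*|\big)f_*\dd w+C_\eps a(1+|\nabla u|).
\]
By the Cauchy-Schwarz inequality, $\int\phi f|N|^2/a\le\cH$. So the second term in \eqref{eq:Iprime} is negligible. By Young's inequality and symmetry in $(v,w)$, the third is at most $C_\eps\int\phi af(1+|\nabla u|)^3$. We obtain
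\begin{equation}\label{eq:Imain}
-\frac12I'=\iint\phi ff_*(1-\chi)K|A|^2+\iint\phi ff_*\chi\big(K|A|^2+A(\nabla K,\xi)\big)+\text{negligible terms}.
\end{equation}

\textbf{Step Two: Coercivity.}
Let $y=(v+w)/2$. Replacing $\phi(v)$ by $\phi(y)$ in the second integral of \eqref{eq:Imain} costs at most $C\eps(\cA+\cH)$. For fixed $y$, the function $U(z)=u(y+z/2)+u(y-z/2)$ is even, and
\[
e^U=ff_*,\qquad\nabla U=\xi/2,\qquad D^2U=(A+A_*)/4 .
\]
After symmetrizing in $(v,w)$, the modified integral becomes
\begin{equation}\label{eq:sym}
4\int\phi(y)\int\chi e^U\big(K|D^2U|^2+D^2U(\nabla K,\nabla U)\big)\dd z\dd y+\frac14\iint\phi(y)ff_*\chi K|A-A_*|^2 .
\end{equation}
By Lemma \ref{lem:coercive}, this is at least
\[
c\iint\phi ff_*\chi K|A|^2+c\cH-C_\eps\int\phi af|\nabla u|^2,
\]
with $c$ independent of $\eps$. We now fix $\eps$ small enough to absorb $C\eps(\cA+\cH)$, and conclude that
\begin{equation}\label{eq:Icoercive}
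-I'\ge c(\cA+\cH)+\text{negligible terms}.
\end{equation}

\textbf{Step Three: The bound $\cB\le C(\cA+\cH+\cE)$.}
Let $V=\phi|\nabla u|^2\nabla u$. Then $\cB=\int aV\cdot\nabla f$. Integrating by parts and symmetrizing the near part of $\nabla a$,
\[
\cB=-\int af\dv V-\frac12\iint ff_*\chi\nabla K\cdot(V-V_*)-\iint ff_*(1-\chi)\nabla K\cdot V .
\]
We have $|\dv V|\le C\phi(|A||\nabla u|^2+|\nabla u|^3)$. On the support of $\chi$,
\[
|V-V_*|\le C\phi|\xi|\big(|\nabla u|^2+|\nabla u_*|^2\big)+C\phi|z||\nabla u_*|^3 .
\]
H\"older's inequality gives $\cB\le C(\cA+\cH)^{1/2}\cB^{1/2}+C\cB^{3/4}\cE^{1/4}$, which proves the bound. Combined with \eqref{eq:Icoercive}, it yields
\begin{equation}\label{eq:IB}
-I'\ge c\cB-C\cE .
\end{equation}

\textbf{Step Four: Closing the inequality for $I$.}
Let $\chi_\rho$ be a cutoff like $\chi$, at scale $\rho\le1$. Since $\dv(zK)=(3-\lambda)K$, we have for each $w$
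\[
(3-\lambda)\int\chi_\rho K\phi f\dd v=-\int\chi_\rho K\,z\cdot\nabla(\phi f)\dd v-\int K\phi f\,z\cdot\nabla\chi_\rho\dd v .
\]
Multiply by $f_*$ and integrate in $w$. Using \eqref{eq:far} in the region $|z|\ge\rho/2$, we get
\[
\cE\le C\rho\int\phi af(1+|\nabla u|)+C_\rho m^2\le C\rho(\cE+\cB)+C_\rho m^2 .
\]
For small $\rho$, \eqref{eq:IB} becomes $-I'\ge c\cB-Cm^2$. Finally, by the Cauchy-Schwarz inequality and \eqref{eq:alower},
\[
I^2\le m\int\psi^3f|\nabla u|^4\le\cB .
\]

\textbf{Step Five: The derivative of $m$.}
We have $m'=\frac12\iint\cL\psi\,ff_*$. Because $\lambda\le1$, we have $|\nabla\psi|+|\Delta\psi|\le C\psi^2$ and $|D^2\psi|\le C\psi\phi$. So $|\cL\psi|\le C\psi\psi_*$ for $|z|\ge1$, by \eqref{eq:far}, and $|\cL\psi|\le CK\psi\phi_*$ for $|z|\le1$. Hence
\[
|m'|\le Cm^2+Cm\|K*(\phi f)\|_{L^\infty}.
\]
For every $\delta>0$, splitting $K$ at radius $\delta$ gives $\|K*(\phi f)\|_{L^\infty}\le C\delta^{2-\lambda}\|\phi f\|_{L^3}+\delta^{-\lambda}m$. The Sobolev inequality for $\psi\sqrt f$ gives
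\begin{equation}\label{eq:Sobolev}
\|\phi f\|_{L^3}\le C(I+m).
\end{equation}
The choice $\delta^2=m/(I+m)$ proves the second inequality in \eqref{eq:ODE}.
\end{proof}

\begin{remark}
This computation also widens the range in \cite[Theorem 1.1]{BJ}. Take a general kernel $K=r^2\alpha(r)$, and put $\lambda(r)=-rK'/K$ and $\phi=\chi=1$. For positive solutions with enough decay to integrate by parts, \eqref{eq:sym} is then exactly $-\frac12$ times the derivative of the Fisher information. The proof of \eqref{eq:Slower} never differentiates $\lambda$, and both coefficients there are non-negative when $-2\sqrt2\le\lambda\le2\sqrt{17}-6$. So the Fisher information is non-increasing whenever
\[
r\alpha'(r)/\alpha(r)\in[4-2\sqrt{17},\,2\sqrt2-2]\qquad\text{for all }r>0 .
\]
The lower endpoint is about $-4.246$, compared with $2-3\sqrt3\simeq-3.196$ in \cite{BJ}.
\end{remark}

\section{Scale-Invariant Smoothing Estimates}\label{sec:smoothing}

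We first integrate the system \eqref{eq:ODE}.

\begin{lem}\label{lem:kappa}
There is $\kappa=\kappa(\gamma)\in(0,\frac12]$ such that every regular solution with $m(0)=\kappa$ satisfies $\kappa/2\le m(t)\le2\kappa$ and $I(t)\le C/t$ for $0<t\le3$.
\end{lem}

\begin{proof}
As long as $t\le3$ and $m\le2\kappa\le1$, we have $I'\le-cI^2+C$. Comparison with a multiple of $1/t$ gives $I\le C/t$, with $C$ independent of $\kappa$ and $I(0)$. Then $|m'|\le C\kappa^{3/2}t^{-\lambda/2}$, so $|m(t)-\kappa|\le C\kappa^{3/2}$. This is less than $\kappa/2$ for small $\kappa$, and a continuity argument finishes the proof.
\end{proof}

Given initial data $\mu\ne0$, define the \textit{intrinsic length} $\ell=\ell(t,v)>0$ as the unique solution of
\begin{equation}\label{eq:ell}
t\int\big(\ell^2+|w-v|^2\big)^{-\lambda/2}\dd\mu(w)=\kappa\ell^2 .
\end{equation}
This is the scale at which \eqref{eq:scaling}, centered at $v$ and with $T=t$, produces a solution with $m(0)=\kappa$. If $\mu$ has mass $M$, then
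\begin{equation}\label{eq:ellupper}
\ell(t,v)\le(Mt/\kappa)^{1/(2+\lambda)}.
\end{equation}

\begin{prop}\label{prop:smoothing}
Let $f$ be a regular solution. For all $t>0$ and $v\in\R^3$, with $\ell=\ell(t,v)$,
\begin{gather}
c\ell^2\le t\,a[f](t,v)\le C\ell^2,\qquad h[f](t,v)\le\frac Ct,\qquad f(2t,v)\le\frac{C\ell^{\lambda-1}}t,\label{eq:zero}\\
|\partial_t^k\nabla^jf(t,v)|\le C_{jk}\,t^{-k}\ell^{-j}f(2t,v)\qquad\text{for all }j,k\ge0 .\label{eq:higher}
\end{gather}
The constants depend only on $\gamma$, $j$ and $k$.
\end{prop}

\begin{proof}
All these estimates are invariant under \eqref{eq:scaling}. We may therefore assume $t=1$, $v=0$ and $\ell=1$, so that $m(0)=\kappa$.

\textbf{Step One: Boundedness.}
By Lemma \ref{lem:kappa} and \eqref{eq:Sobolev}, we have $\|f(s)\|_{L^3(B_4)}\le C$ and $c\le m(s)\le C$ for $s\in[\frac14,3]$. Split $K$ and $\nabla K$ at radius $1$. The near parts lie in $L^{3/2}$ and $L^{6/5}$ respectively, and the far parts contribute at most $Cm$ on $B_3$. Together with \eqref{eq:alower}, this gives
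\[
c\le a\le C\quad\text{on }[\tfrac14,3]\times B_3,\qquad\sup_{1/4\le s\le3}\|\nabla a(s)\|_{L^6(B_3)}\le C .
\]
So $\partial_tf=\dv(a\nabla f-f\nabla a)$ is a linear, uniformly parabolic equation on this cylinder, with drift in $L^\infty_tL^p_v$ for some $p>3$. For such equations, Aronson and Serrin \cite{AS} prove local boundedness in terms of the $L^2$ norm, interior H\"older estimates, and the Harnack inequality. For some $\beta\in(0,1)$ we obtain
\[
\|f\|_{C^\beta([\frac12,2]\times B_2)}\le C,\qquad\sup_{[\frac12,\frac32]\times B_1}f\le Cf(2,0).
\]
The first bound and $m(1)\le C$ give $h[f](1,0)\le C$. This proves \eqref{eq:zero}.

\textbf{Step Two: Derivatives in $v$.}
The distributions $K$ and $\Delta K$ are locally finite measures. Away from the origin, all their derivatives are bounded by multiples of $\psi$. Hence a bound on $f$ in $L^\infty_tC^{j,\beta}_v$ on a cylinder, together with $m\le C$, bounds $a$ and $h[f]$ in the same norm on any smaller concentric cylinder. The interior Schauder estimates require only spatial H\"older regularity of the coefficients \cite{Brandt}. Applied to \eqref{eq:nondiv}, they bound $f$ in $L^\infty_tC^{j+2,\beta}_v$ on a smaller cylinder. By iteration, all spatial derivatives of $a$ and $h[f]$ are bounded on $[\frac34,\frac32]\times B_1$. The linear Schauder estimates now give
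\[
|\nabla^jf(1,0)|\le C_j\sup_{[\frac12,\frac32]\times B_1}f\le C_jf(2,0),
\]
which is \eqref{eq:higher} for $k=0$.

\textbf{Step Three: Derivatives in $t$.}
Suppose \eqref{eq:higher} holds for at most $k$ time derivatives, for all $j$, at all points, and for all regular solutions. Let $i\le k$. Then $|\partial_t^if(1,w)|\le Cf(2,w)$ for all $w\in\R^3$. For $w\in B_1$, \eqref{eq:zero} and Step One give $\ell(1,w)^2\ge c\,a(1,w)\ge c$ and $f(2,w)\le C$. So $|\partial_t^i\nabla^jf(1,w)|\le C$ on $B_1$. Split $K$ smoothly into a part supported in $B_1$ and a far part. Placing the spatial derivatives on $f$ in the first and on the kernel in the second,
\[
|\partial_t^i\nabla^ja(1,0)|\le C+Cm(2)\le C .
\]
Applying $\partial_t^k\nabla^j$ to $\partial_tf=a\Delta f-f\Delta a$ gives \eqref{eq:higher} with $k+1$ time derivatives.
\end{proof}

The bounds \eqref{eq:mainbounds} follow from \eqref{eq:zero} and \eqref{eq:ellupper}, because $\lambda/(2+\lambda)=(2+\gamma)/\gamma$.

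\section{Concluding the Well-Posedness Theorem}\label{sec:conclusion}

Call a global weak solution \textit{admissible} if, for $t>0$, it is a smooth classical solution satisfying \eqref{eq:zero} and \eqref{eq:higher}. Regular solutions are admissible.

\begin{lem}\label{lem:compact}
Let $f_n$ be admissible solutions whose initial data $\mu_n$ converge narrowly to $\mu\ne0$. Then a subsequence converges to an admissible solution with initial data $\mu$. The convergence holds in $C^\infty_{\rm loc}((0,\infty)\times\R^3)$, and in $L^1(\R^3)$ at each positive time.
\end{lem}

\begin{proof}
The masses $M_n$ converge to the mass $M$ of $\mu$. By \eqref{eq:ell}, the lengths $\ell_n$ converge pointwise to $\ell$. They are bounded above and below, uniformly in $n$, on compact subsets of $(0,\infty)\times\R^3$. By \eqref{eq:zero} and \eqref{eq:higher}, a subsequence of $f_n$ converges in $C^\infty_{\rm loc}$ to some $f\ge0$.

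From \eqref{eq:weak}, \eqref{eq:Lbound} and \eqref{eq:mainbounds},
\begin{equation}\label{eq:modulus}
\Big|\int\varphi f_n(t)\dd v-\int\varphi\dd\mu_n\Big|\le C\|D^2\varphi\|_{L^\infty}M_n(M_nt)^{2/(2+\lambda)}.
\end{equation}
Take $\varphi$ to be a cutoff that vanishes on $B_{R/2}$ and equals $1$ outside $B_R$. Since the $\mu_n$ are tight, so are the $f_n(t)$ for each $t$. Hence $f_n(t)\to f(t)$ in $L^1$, and $f(t)$ has mass $M$. Splitting the kernel as in Section \ref{sec:smoothing}, we see that $a[f_n]$ and its spatial derivatives converge pointwise to those of $a[f]$. Thus $f$ solves \eqref{eq:nondiv} classically and satisfies \eqref{eq:zero}, \eqref{eq:higher} and \eqref{eq:mainbounds}.

The bound on $a[f]$ in \eqref{eq:mainbounds} is integrable at $t=0$, so \eqref{eq:energy} holds. Passing to the limit in \eqref{eq:modulus} shows that $f(t)\to\mu$ vaguely as $t\to0$. Since the mass is constant, this convergence is narrow, and $f$ is narrowly continuous at positive times for the same reason. Finally, multiply \eqref{eq:nondiv} by $\varphi\in C_c^\infty$, integrate over $[s,t]\times\R^3$, and symmetrize. Letting $s\to0$ gives \eqref{eq:weak}.
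\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Approximate $\mu$ narrowly by data of the form in Proposition \ref{prop:regular}. Lemma \ref{lem:compact} gives an admissible solution $f$ with initial data $\mu$, and it satisfies \eqref{eq:mainbounds}. We have $\partial_tf\ge a[f]\Delta f$, with $a[f]$ locally bounded above and below. If $f$ vanished at some point $(t_0,v_0)$ with $t_0>0$, the strong maximum principle would force $f(t_0)\equiv0$, contradicting $M>0$. Uniqueness follows from Theorem \ref{thm:contraction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:asymptotics}]
The solutions of Theorem \ref{thm:main} are admissible. So part (1) follows from Lemma \ref{lem:compact} and uniqueness.

For part (2), let $\Psi$ be the value at time $1$ of the solution starting from $\delta_0$. It is a smooth, positive probability density, and it is radial by uniqueness. Apply \eqref{eq:scaling} with $x=0$ and $\ell=(MT)^{1/|\gamma|}$. Then $\tilde f(1,\cdot)$ is the left-hand side of \eqref{eq:profile} at time $T$. The initial data of $\tilde f$ is the image of $\mu/M$ under $v\mapsto v/\ell$. This converges narrowly to $\delta_0$ as $T\to\infty$, and it equals $\delta_0$ if $\mu=M\delta_0$. The claim follows from part (1) and uniqueness.
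\end{proof}

\begin{remark}
Condition \eqref{eq:energy} is not needed near $t=0$. Suppose $f$ is a weak solution on $[s,T]$ for every $s>0$, and $f_s\to\mu$ narrowly as $s\to0$. Then $f_{s+\cdot}$ is the solution starting from $f_s$. By Theorem \ref{thm:asymptotics}(1), $f$ is the solution starting from $\mu$.
\end{remark}

\appendix
\section{Technical Inequalities}\label{sec:appendix}

\begin{lem}\label{lem:kernels}
For distinct $v,w,x\in\R^3$, the following hold.
\begin{enumerate}
\item $|\cK_{\eps,R}(v,w,x)|\le CK(v-w)\big(K(v-x)+K(w-x)\big)$ for $0\le\eps<R\le\infty$.
\item $|\cK_{1,\infty}(v,w,x)|\le CK(v-w)$.
\item $-\cK_{\eps,\infty}(v,w,x)\ge K(v-w)\big(K_{\eps,\infty}(v-x)+K_{\eps,\infty}(w-x)\big)$ for $\eps>0$.
\end{enumerate}
\end{lem}

\begin{proof}
By translation, assume $x=0$. Let $k=K_{\eps,R}$, $E(v)=vk(v)$ and $z=v-w$. Then
\[
-\cK_{\eps,R}=K(z)\Big(\dv E(v)+\dv E(w)-2\lambda\frac{z\cdot(E(v)-E(w))}{|z|^2}\Big).
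\]
The integral formula for $k$ gives $0\le k\le K$ and $|DE|\le CK$. It also gives $|DE|\le C$ when $\eps=1$, which proves (2).

For (1) it suffices to show $|E(v)-E(w)|\le C|z|(K(v)+K(w))$. If $|z|\le\frac12\max(|v|,|w|)$, this follows from the mean value theorem. Otherwise it follows from $|E(v)|\le|v|K(v)\le2|z|K(v)$ and the same bound at $w$.

For (3), let $R=\infty$. Then $k$ is decreasing in $|v|$, while
\[
|v|^\lambda k(v)=\frac1{\Gamma(\lambda/2)}\int_0^{|v|^2/\eps}e^{-s}s^{\lambda/2-1}\dd s
\]
is increasing. The second fact gives $\dv E\ge(3-\lambda)k$. The first gives
\[
2z\cdot(E(v)-E(w))=|z|^2\big(k(v)+k(w)\big)+\big(|v|^2-|w|^2\big)\big(k(v)-k(w)\big)\le|z|^2\big(k(v)+k(w)\big).
\]
Hence $-\cK_{\eps,\infty}\ge(3-2\lambda)K(z)(k(v)+k(w))$, and $3-2\lambda\ge1$.
\end{proof}

\begin{lem}\label{lem:trilinear}
For finite non-negative measures $f$ and $g$,
\[
\int a[f+g]^2\dd(f+g)\le C\Big(\int a[f]^2\dd f+\int a[g]^2\dd g\Big).
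\]
\end{lem}

\begin{proof}
By monotone convergence we may replace $K$ by $\min(K,n)$, so that all integrals are finite. One of $|v-w|$ and $|x-w|$ is at least $|v-x|/2$. Therefore
\[
K(v-w)K(x-w)\le2K(v-x)\big(K(v-w)+K(x-w)\big).
\]
Integrating against $\dd f(v)\dd f(x)\dd g(w)$ gives $\int a[f]^2\dd g\le4\int a[f]a[g]\dd f$. The same holds with $f$ and $g$ exchanged. Let
\[
S=\int a[f]^2\dd g+\int a[g]^2\dd f,\qquad D=\int a[f]^2\dd f+\int a[g]^2\dd g .
\]
The Cauchy-Schwarz inequality gives $S\le4\sqrt{SD}$, so $S\le16D$. The left-hand side in the lemma is at most $2(S+D)$.
\end{proof}

\begin{lem}\label{lem:Riesz}
Let $Y$ be a spherical harmonic of degree $n$ and let $-\lambda<\re\nu<0$. With $G_n$ as in \eqref{eq:G},
\[
K*\big(|\cdot|^{-3-\nu}Y\big)(v)=\frac c{G_n(\nu)}\,|v|^{-\lambda-\nu}Y(\hat v),
\]
where $c>0$ depends only on $\lambda$.
\end{lem}

\begin{proof}
The convolution converges absolutely for $v\ne0$. By \cite[Chapter IV, Theorem 4.1]{SW}, for $0<\re\beta<3$ the Fourier transform of $|v|^{-\beta}Y(\hat v)$ is
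\[
i^{-n}\pi^{3/2}2^{3-\beta}\,\frac{\Gamma\big(\frac{n+3-\beta}2\big)}{\Gamma\big(\frac{n+\beta}2\big)}\,|\zeta|^{\beta-3}\,Y(\zeta/|\zeta|).
\]
In particular, $\widehat K=c|\zeta|^{\lambda-3}$. Comparing the cases $\beta=3+\nu$ and $\beta=\lambda+\nu$ gives the formula.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} D.~G. Aronson and J.~Serrin. Local behavior of solutions of quasilinear parabolic equations. \emph{Arch. Rational Mech. Anal.}, 25, 1967.

\bibitem{BJ} D.~Bowman and S.~Ji. Global existence for an isotropic Landau model. arXiv:2403.10810, 2024.

\bibitem{Brandt} A.~Brandt. Interior Schauder estimates for parabolic differential- (or difference-) equations via the maximum principle. \emph{Israel J. Math.}, 7, 1969.

\bibitem{DGGL} L.~Desvillettes, W.~Golding, M.~P. Gualdani, and A.~Loher. Production of the Fisher information for the Landau-Coulomb equation with $L^1$ initial data. arXiv:2410.10765, 2024.

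\bibitem{Fournier} N.~Fournier. Uniqueness of bounded solutions for the homogeneous Landau equation with a Coulomb potential. \emph{Comm. Math. Phys.}, 299, 2010.

\bibitem{FT} N.~Fournier and Y.~Tardy. A simple proof of non-explosion for measure solutions of the Keller-Segel equation. \emph{Kinet. Relat. Models}, 16, 2023.

\bibitem{GGN} N.~Gismondi, W.~Golding, and M.~Novack. A sharp rigidity/flexibility threshold for the isotropic Landau equation. arXiv:2608.13758, 2026.

\bibitem{GKS} P.~T. Gressman, J.~Krieger, and R.~M. Strain. A non-local inequality and global existence. \emph{Adv. Math.}, 230(2):642--648, 2012.

\bibitem{GG16} M.~Gualdani and N.~Guillen. Estimates for radial solutions of the homogeneous Landau equation with Coulomb potential. \emph{Anal. PDE}, 9, 2016.

\bibitem{GG22} M.~Gualdani and N.~Guillen. Hardy's inequality and the isotropic Landau equation. \emph{J. Funct. Anal.}, 283(6):109559, 2022.

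\bibitem{GZ} M.~P. Gualdani and N.~Zamponi. Global existence of weak even solutions for an isotropic Landau equation with Coulomb potential. \emph{SIAM J. Math. Anal.}, 50(4):3676--3714, 2018.

\bibitem{GS} N.~Guillen and L.~Silvestre. The Landau equation does not blow up. \emph{Acta Math.}, 2025. arXiv:2311.09420.

\bibitem{HW} A.~Haraux and F.~B. Weissler. Non-uniqueness for a semilinear initial value problem. \emph{Indiana Univ. Math. J.}, 31, 1982.

\bibitem{HJL} L.-B. He, J.~Ji, and Y.~Luo. Existence, uniqueness and smoothing estimates for spatially homogeneous Landau-Coulomb equation in $H^{-1/2}$ space with polynomial tail. Preprint, 2024.

\bibitem{JiSphere} S.~Ji. Bounds for the optimal constant of the Bakry-\'Emery $\Gamma_2$ criterion inequality on $\mathbb{RP}^{d-1}$. arXiv:2408.13954, 2024.

\bibitem{JiDiss} S.~Ji. Dissipation estimates of the Fisher information for the Landau equation. arXiv:2410.09035, 2024.

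\bibitem{KS} J.~Krieger and R.~M. Strain. Global solutions to a non-local diffusion equation with quadratic non-linearity. \emph{Comm. Partial Differential Equations}, 37(4):647--689, 2012.

\bibitem{SW} E.~M. Stein and G.~Weiss. \emph{Introduction to Fourier Analysis on Euclidean Spaces}. Princeton University Press, 1971.

\bibitem{TV} G.~Toscani and C.~Villani. Probability metrics and uniqueness of the solution to the Boltzmann equation for a Maxwell gas. \emph{J. Statist. Phys.}, 94, 1999.

\bibitem{Xu} L.~Xu. Macroscopic $L^\infty$ bounds for the homogeneous Landau--Coulomb equation. arXiv:2611.17000, 2026.

\bibitem{Yafaev} D.~Yafaev. Sharp constants in the Hardy-Rellich inequalities. \emph{J. Funct. Anal.}, 168, 1999.

\end{thebibliography}

\end{document}
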